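\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\Min}{\mathbb E^{2,1}}
\newcommand{\Nil}{{\rm Nil}_3}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title[Harmonic diffeomorphisms and isometric embeddings of $\Hy$]
{Harmonic diffeomorphisms onto the hyperbolic plane and its isometric
embeddings in Minkowski $3$-space}
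\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine which holomorphic quadratic differentials on the disc or the plane
are Hopf differentials of harmonic diffeomorphisms onto the hyperbolic plane $\Hy$.
By means of the associated family and the Sym formula, we then obtain a necessary
and sufficient condition for an entire surface of constant negative curvature in
Minkowski $3$-space to be complete. This classifies the isometric embeddings
of $\Hy$ in Minkowski $3$-space, and the entire minimal graphs in $\Hy\times\R$.
\end{abstract}
\maketitle

\section*{Introduction}
Harmonic maps into the hyperbolic plane $\Hy$ govern several classes of surfaces.
They are the Gauss maps of spacelike surfaces of constant mean or Gauss curvature
in Minkowski $3$-space $\Min$ and of minimal graphs in the Heisenberg group $\Nil$.
They are also the horizontal parts of minimal surfaces in $\Hy\times\R$.

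Wan \cite{Wan} and Wan and Au \cite{WA} attached a canonical harmonic embedding
into $\Hy$ to each holomorphic quadratic differential $Q$ on the disc $\D$, and to each
nonconstant one on $\C$. Fern\'andez and Mira \cite{FM} used this to classify the entire
minimal graphs in $\Nil$. The embedding need not be onto, and it is a basic
problem to decide from $Q$ when it is. It is onto if $Q$ is bounded in the
Poincar\'e metric \cite{Wan}. It is not onto if $Q$ is a polynomial on $\C$
\cite{HTTW}, nor for several transcendental classes \cite{ATW}. Schoen conjectured that
it is never onto when the domain is $\C$, and Collin and Rosenberg \cite{CR} disproved this.
To our knowledge no general criterion has been available.

A second problem goes back to Hano and Nomizu \cite{HN}, who found isometric
embeddings of $\Hy$ in $\Min$ other than the hyperboloid. It asks for all
such embeddings. After the existence results of \cite{Li, GJS},
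Bonsante, Seppi and Smillie \cite{BSS1} showed that the entire convex surfaces of curvature $-1$
are parametrized by their \textit{null support functions}
$\varphi:\mathbb S^1\to\R\cup\{+\infty\}$. What remained was to decide which of these
surfaces are complete. In \cite{BSS2} they gave two sufficient conditions for completeness
and two for incompleteness, in terms of the growth of $\varphi(\theta_0+\vartheta)-\varphi(\theta_0)$.
Completeness holds for growth at most linear along a sequence, or at most a small multiple of
$|\vartheta|\log\log(1/|\vartheta|)$. It fails for growth at least
$|\vartheta|^{a}$ with $a<1$, or at least of order $|\vartheta|\log(1/|\vartheta|)$ on one side with
$\varphi=+\infty$ on the other. Their results allow variable curvature, which we do not treat,
but leave a gap even for constant curvature.

In this paper we solve both problems. We show that the harmonic embedding fails to be onto exactly when $Q$
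has a \textit{funnel}. This is a flat region $|v|<W(t)$ around a vertical half-trajectory, with
\[
\int^\infty e^{-W(t)}\,dt<\infty
\]
(Theorem \ref{thm:onto}). It follows that the entire minimal graphs in $\Hy\times\R$
are classified by holomorphic data (Corollary \ref{cor:graphs}). We then show that the surface of
curvature $-1$ with null support function $\varphi$ is complete if and only if
\begin{equation}\label{eq:wiener}
\sum_{j\ge0}\ \sup_{e^{-j-1}\le|\vartheta|\le e^{-j}}
\exp\Big(-\frac{\varphi(\theta_0+\vartheta)-\varphi(\theta_0)}{|\vartheta|}\Big)=\infty
\end{equation}
at every $\theta_0$ where $\varphi$ is finite (Corollary \ref{cor:isometric}).

The approach comes from the work of Dorfmeister, Inoguchi and Kobayashi \cite{DIK} on minimal
surfaces in $\Nil$. There a loop of flat connections produces an associated family in
which the metric varies but one solution of the sinh-Gordon equation, the support, stays fixed.
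The surfaces are recovered by differentiating the frame in the spectral parameter $\lambda$.
We use the same loop of connections. The Sym formula at $\lambda=1$ gives a surface of
curvature $-1$ whose developing map is the member $\lambda=i$ of the family, so the second problem
becomes a case of the first. Since the sinh-Gordon solution does not depend on $\lambda$,
a funnel for any member is a region where the frame at $\lambda=1$ is nearly explicit.
Integrating the Sym formula there translates funnels into the growth of $\varphi$. In this way $\varphi$
decides surjectivity for the whole associated family (Theorem \ref{thm:family}).

Some tools are borrowed. Exponential decay in flat regions is used in \cite{Minsky, HTTW}.
The comparison of frames with the flat solution is in the spirit of Dumas and Wolf \cite{DW}, and
barriers for these surfaces are central to \cite{BSS1,BSS2}. Our criteria resemble that of
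\v{S}ari\'c \cite{Saric} for shear coordinates of circle homeomorphisms.

Sections \ref{sc:harmonic} and \ref{sc:Sym} recall harmonic maps and the Sym formula, and
Section \ref{sc:funnel} introduces funnels. The two characterizations are proved in Sections
\ref{sc:onto} and \ref{sc:complete}. Section \ref{sc:examples} contains examples with
sharp constants, and Appendix \ref{sc:local} contains the local estimates.

\section{Harmonic maps into $\Hy$}\label{sc:harmonic}
\subsection{}
Let $\Min$ be $\R^3$ with the form $x_1^2+x_2^2-x_3^2$, and let $\Hy$ be the upper sheet of
$\langle X,X\rangle=-1$. Throughout, $\Sigma$ is $\D$ or $\C$, all maps are smooth, and
$C$ denotes a constant that may change from line to line.

Let $N:\Sigma\to\Hy$ be a harmonic map with positive Jacobian. We normalize its
\textit{Hopf differential} as $Q=q\,dz^2=4\langle N_z,N_z\rangle dz^2$. It is holomorphic, and
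there is a function $u$ with $e^{2u}>|q|$ such that
\begin{equation}\label{eq:Gauss}
\langle dN,dN\rangle=\tfrac14\,|e^udz+e^{-u}\bar q\,d\bar z|^2,\qquad
\Delta u=\tfrac14\,(e^{2u}-|q|^2e^{-2u}).
\end{equation}
Put $ds^2=e^{2u}|dz|^2$ and define $\omega:\Sigma\to(0,\infty]$ by $|Q|=e^{-2\omega}ds^2$. Then
\begin{equation}\label{eq:compare}
\tfrac14(1-e^{-2\omega})^2\,ds^2\le\langle dN,dN\rangle\le ds^2 .
\end{equation}
We call $N$ \textit{complete} if $ds^2$ is complete. By \eqref{eq:compare}, an orientation preserving
harmonic diffeomorphism onto $\Hy$ is complete.

\begin{Theorem}[\cite{Wan,WA}]\label{thm:Wan}
A holomorphic differential $q\,dz^2$ on $\Sigma$ is the Hopf differential of a complete harmonic map
with positive Jacobian, unless $\Sigma=\C$ and $q$ is constant, in which case it is not.
The map is unique up to isometries of $\Hy$.
\end{Theorem}
Such a map is moreover injective \cite{CT,Wan}.
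In a \textit{natural coordinate} $\zeta=x+iy$, that is, one with $Q=d\zeta^2$, we have $u=\omega$ and
\begin{equation}\label{eq:sinh}
\langle dN,dN\rangle=\cosh^2\omega\,dx^2+\sinh^2\omega\,dy^2,\qquad
\Delta\omega=\sinh\omega\cosh\omega .
\end{equation}
Differentiating $\tanh\omega$ twice, we obtain the pair of inequalities
\begin{equation}\label{eq:subsuper}
\Delta\omega\ge\omega,\qquad \Delta\tanh\omega\le\tanh\omega .
\end{equation}

\subsection{}
Identify $\Min$ with $\mathfrak{su}_{1,1}$, where $\langle X,Y\rangle=2\operatorname{tr}(XY)$, by
taking as standard basis
\[
\mathcal E_1=\frac12\begin{pmatrix}0&-i\\ i&0\end{pmatrix},\quad
\mathcal E_2=\frac12\begin{pmatrix}0&1\\ 1&0\end{pmatrix},\quad
\mathcal E_3=\frac12\begin{pmatrix}i&0\\ 0&-i\end{pmatrix}.
\]
For $\lambda\in\mathbb S^1$ set
\begin{gather*}
\eta^\lambda=\tfrac12(\lambda^{-1}e^udz+\lambda e^{-u}\bar q\,d\bar z),\qquad
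\varpi=-i(u_zdz-u_{\bar z}d\bar z),\\
\mathcal A^\lambda=\frac12\begin{pmatrix}i\varpi&\eta^\lambda\\
\overline{\eta^\lambda}&-i\varpi\end{pmatrix}.
\end{gather*}
By \eqref{eq:Gauss} and the holomorphicity of $q$, the connections $d+\mathcal A^\lambda$ are flat.
Up to a constant gauge they are the connections of \cite[Section 5]{DIK}, where $e^u$ is the support function.
Let $F^\lambda:\Sigma\to{\rm SU}_{1,1}$ solve $(F^\lambda)^{-1}dF^\lambda=\mathcal A^\lambda$, with an
initial value independent of $\lambda$ and chosen so that $\ad(F^1)\mathcal E_3=N$. The maps
\[
N^\lambda=\ad(F^\lambda)\mathcal E_3
\]
form the \textit{associated family} of $N$. Each is harmonic, with
$\langle dN^\lambda,dN^\lambda\rangle=|\eta^\lambda|^2$ and Hopf differential $\lambda^{-2}Q$.
The metric $ds^2$ and the function $\omega$ do not depend on $\lambda$. In particular, if $N$ is complete, so is
every $N^\lambda$.

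\section{Sym formula}\label{sc:Sym}
\subsection{}
The following form of the Sym formula is known, see \cite{Kob}. The surface $X+N$ below is,
up to sign conventions, the map $m$ of \cite[Section 6]{DIK}.

\begin{Theorem}\label{thm:Sym}
The map $X=i\lambda(\partial_\lambda F^\lambda)(F^\lambda)^{-1}|_{\lambda=1}$ is a spacelike immersion
of curvature $-1$ with unit normal $N$, and
\begin{equation}\label{eq:forms}
\langle dX,dX\rangle=\langle dN^i,dN^i\rangle,\qquad
\Re Q=\langle dN,dN\rangle-\langle dX,dX\rangle .
\end{equation}
The form $\langle dX,dN\rangle$ is positive and conformal. The surface $X+N$ has constant mean curvature and
induced metric $ds^2$. In a natural coordinate, the frame $E_k=\ad(F^1)\mathcal E_k$ satisfies
\begin{equation}\label{eq:frame}
\begin{aligned}
dX&=\sinh\omega\,dx\,E_1+\cosh\omega\,dy\,E_2,&
dE_1&=\varpi E_2+\cosh\omega\,dx\,N,\\
dN&=\cosh\omega\,dx\,E_1+\sinh\omega\,dy\,E_2,&
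dE_2&=-\varpi E_1+\sinh\omega\,dy\,N,
\end{aligned}
\end{equation}
where $\varpi=\omega_xdy-\omega_ydx$.
\end{Theorem}
\begin{proof}
We have $dN=\ad(F^1)[\mathcal A^1,\mathcal E_3]$ and
$dX=\ad(F^1)(i\lambda\partial_\lambda\mathcal A^\lambda)|_{\lambda=1}$. Write $c_1E_1+c_2E_2$ as
$c_1+ic_2$. Then $dN=\eta^1$, $dX=i\eta^i$ and $d(X+N)=e^udz$. All assertions follow from these formulas and
$dE_k=\ad(F^1)[\mathcal A^1,\mathcal E_k]$.
\end{proof}

\subsection{}
By a \textit{hyperbolic graph} we mean a spacelike surface $S\subset\Min$ of curvature $-1$ which is the graph
$x_3=f(x_1,x_2)$ of a convex function on $\R^2$. This notion is invariant under the identity component of the
isometry group. Put $\ell(\theta)=(\cos\theta,\sin\theta,1)$. The \textit{null support function} of $S$ is
\[
\varphi(\theta)=\sup_{X\in S}\langle X,\ell(\theta)\rangle .
\]
\begin{Theorem}[\cite{BSS1}]\label{thm:BSS}
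The map $S\mapsto\varphi$ is a bijection from hyperbolic graphs to lower semicontinuous functions
$\mathbb S^1\to\R\cup\{+\infty\}$ that are finite at three or more points.
\end{Theorem}

Orient $S$ by projection to the $(x_1,x_2)$-plane, and give it the complex structure $j$
of its second fundamental form. Its future unit normal $N$ is then harmonic \cite{Milnor}, with positive Jacobian.

\begin{Lemma}\label{lem:entire}
The harmonic map $N$ is complete, and its Sym formula gives $S$ up to translation.
\end{Lemma}
\begin{proof}
Let $J$ be the rotation of the tangent plane by $\pi/2$. The shape operator $B$ has determinant $1$, so
$j=JB$ and $dN\circ j=J\circ dX$. The map in Theorem \ref{thm:Sym} satisfies the same identity, which
determines $dX$.

After a Lorentz transformation, $N=(0,0,1)$ at some point. By strict convexity, $x_3$ is then a proper
function on $S$, bounded below. Hence $X+N$ is a proper spacelike immersion. Such a surface is an entire graph \cite[Section 1]{BSS1},
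and entire spacelike graphs of constant mean curvature are complete \cite{CY}.
\end{proof}

\section{Funnels}\label{sc:funnel}
\subsection{}
A Lipschitz function $W:[0,\infty)\to\R$ is \textit{admissible} if $\int_0^\infty e^{-W}dt<\infty$.
It then tends to $+\infty$. For $t_0\geq 0$ such that $W>0$ on $[t_0,\infty)$, put
\[
\Omega_W=\{w=t+iv\ |\ t>t_0,\ |v|<W(t)\}.
\]
\begin{Definition}
A \textit{funnel} of $Q$ is a holomorphic map $\iota:\Omega_W\to\Sigma$, with $W$ admissible, such that
$\iota^*Q=-dw^2$.
\end{Definition}

\begin{Lemma}\label{lem:regular}
Let $c_j\ge0$ be summable and let $0<\varepsilon<1$. There is a smooth admissible $W$ with
$|W'|,|W''|\le\varepsilon$ and $e^{-W}\ge c_j$ on $[j,j+1]$ for all $j\ge0$.
\end{Lemma}
\begin{proof}
Take $e^{-W(t)}=2\sum_j(c_j+2^{-j})\sech(\varepsilon(t-j)/2)$.
\end{proof}

If $W_0$ is admissible, then $c_j=\max_{[j,j+1]}e^{-W_0}$ is summable, so $W_0$ lies above a function as in the lemma.
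By \textit{shrinking} a domain we mean passing to such a function, subtracting a constant from it, or increasing $t_0$.

\subsection{}
Fix $\alpha$ with $|\alpha|<\pi/2$, and take $\varepsilon=\frac1{100}\cos\alpha$ when shrinking.
For admissible $V$ and $x_0$ such that $V>0$ on $[x_0,\infty)$, put
\begin{gather*}
v=y\cos\alpha-x\sin\alpha,\qquad
D_V=\{x+iy\ |\ x>x_0,\ |v|<V(x)\},\\
\delta=\exp\big(-\tfrac34(V(x)-|v|)\big).
\end{gather*}
We call the line $v=0$ the \textit{axis}.

\begin{Lemma}\label{lem:oblique}
For $\lambda=ie^{i\alpha}$, the differential $\lambda^{-2}Q$ has a funnel if and only if there is a holomorphic
map $\iota:D_V\to\Sigma$ with $\iota^*Q=d\zeta^2$, $\zeta=x+iy$, for some admissible $V$.
\end{Lemma}
\begin{proof}
Put $\zeta=e^{i\alpha}w$, so that $x=t\cos\alpha-v\sin\alpha$. After shrinking, $x$ and $t$ are
bi-Lipschitz functions of each other along each of the curves $v=\pm W(t)$, and along each of the curves
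$v=\pm V(x)$. Hence every $e^{i\alpha}\Omega_W$ contains some $D_V$, and conversely.
\end{proof}

\begin{Lemma}\label{lem:decay}
Suppose $|V'|,|V''|\le\varepsilon$. Let $r$ be a bounded $C^2$ function on $\overline{D_V}$ with
$r_{xx}+ar_{yy}\ge r$, where $1\le a\le\frac{11}{10}$. Then $r\le C\delta$.
\end{Lemma}
\begin{proof}
Each function $b_\pm=\exp(\frac34(\pm v-V(x)))$ satisfies
\[
(b_\pm)_{xx}+a(b_\pm)_{yy}\le
\Big(\tfrac34\varepsilon+\tfrac9{16}\big((|\sin\alpha|+\varepsilon)^2+a\cos^2\alpha\big)\Big)b_\pm\le b_\pm .
\]
Choose $C$ so that $r\le C(b_++b_-)$ on $\partial D_V$. The maximum principle gives
$r\le C(b_++b_-)+\sigma e^x$ for every $\sigma>0$. Let $\sigma\to0$.
\end{proof}

\subsection{}
We also need two local estimates, proved in Appendix \ref{sc:local}.

\begin{Lemma}\label{lem:local}
\mbox{}
\begin{enumerate}
\item A solution $\omega\ge0$ of $\Delta\omega=\sinh\omega\cosh\omega$ on the unit disc satisfies $\omega(0)\le\log6$.
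\item If $N$ is complete, then $e^{-2\omega}$ is Lipschitz with respect to $ds^2$. There is a constant $p>1$ such that,
in natural coordinates, $|\nabla\omega|\le p\,\omega$ wherever $\omega\le1$.
\end{enumerate}
\end{Lemma}
On the set $\omega\le1$ the flat metric $|Q|$ is comparable to $ds^2$. So if $N$ is complete, a $|Q|$-geodesic can be
continued as long as $\omega\le1$. In particular, if $\omega\le e^{-pL}$ at a point, then the exponential map of $|Q|$
is defined on the disc of radius $L$ about that point, and $\omega\le1$ on this disc.

\section{Characterization of harmonic diffeomorphisms onto $\Hy$}\label{sc:onto}
\subsection{}
We can now state the first main result.

\begin{Theorem}\label{thm:onto}
Let $N:\Sigma\to\Hy$ be a complete harmonic map with positive Jacobian and Hopf differential $Q$.
Then the following statements are equivalent{\rm:}
\begin{enumerate}
\item $N$ is not a diffeomorphism onto $\Hy$.
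\item The metric $\langle dN,dN\rangle$ is incomplete.
\item $Q$ has a funnel.
\end{enumerate}
Moreover, $\omega$ is integrable along the axis $v=0$ of every funnel.
\end{Theorem}
\begin{proof}
A local isometry from a complete surface to $\Hy$ is a covering, so (1) and (2) are equivalent.
In a coordinate $w=t+iv$ with $Q=-dw^2$ we have
\begin{equation}\label{eq:metric}
\langle dN,dN\rangle=\sinh^2\omega\,dt^2+\cosh^2\omega\,dv^2 .
\end{equation}
For an integer $m\ge2$, let $\chi(t)\in[0,1]$ be a cut-off function supported in $(0,m+1)$ and equal to $1$ on $[1,m]$,
with $C^2$ norm bounded independently of $m$. Let $\mathbf 1_m$ be the indicator function of
$\{t\in[0,1]\cup[m,m+1]\}$, and let $\mu$ be length measure on the axis.

$(3)\Rightarrow(2)$: After shrinking and translating $t$, we may assume that $t_0=0$ and $W\ge2$, and,
by Lemma \ref{lem:local}(1), that $\omega$ is bounded on $\Omega_W$. Choose a smooth $\rho\geq0$ with
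$\rho=0$ on $(-\infty,\frac12]$ and $\rho=1$ on $[1,\infty)$. The function
$T=\chi(t)e^{-|v|}\rho(W(t)-|v|)$ has compact support in $\Omega_W$, and
\[
\Delta T-T\le-2\chi\mu+Ce^{-W}\mathbf 1_{\{W-1\le|v|\le W\}}+Ce^{-|v|}\mathbf 1_m
\]
as distributions. By \eqref{eq:subsuper}, $\int\omega(\Delta T-T)\ge0$. Therefore
\[
2\int_1^m\omega(t,0)\,dt\le C\int_0^\infty e^{-W}dt+C
\]
for all $m$. By \eqref{eq:metric} the axis has finite length for $\langle dN,dN\rangle$, while it has infinite
length for $ds^2\ge|Q|$. The two metrics are comparable on compact sets. Hence the axis lies in no compact set,
and $\langle dN,dN\rangle$ is incomplete.

$(2)\Rightarrow(3)$: We proceed in three steps.

{\bf Step I.} \textit{A half-trajectory on which $\omega$ is integrable.}
Let $\gamma$ be a divergent path of finite length for $\langle dN,dN\rangle$. Parametrize it by $ds^2$-arclength
$\sigma\in[0,\infty)$. By \eqref{eq:compare} and Lemma \ref{lem:local}(2), the function $1-e^{-2\omega(\gamma(\sigma))}$ is
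integrable and Lipschitz. Thus $\omega\to0$ along $\gamma$. Discarding an initial arc, we may assume
$\omega\le e^{-10p}$ on $\gamma$. Continue a coordinate $w$ with $Q=-dw^2$ along $\gamma$, obtaining a
plane curve $w(\sigma)=t(\sigma)+iv(\sigma)$. By \eqref{eq:metric},
\[
\int_\gamma\omega\,|dt|<\infty,\qquad\int_\gamma|dv|<\infty .
\]
So we may also assume $w(0)=0$ and $|v(\sigma)|<1$.

The exponential map of $|Q|$ at $\gamma(\sigma)$ gives an inverse of $w$ on the rectangle
$R_\sigma=\{|t-t(\sigma)|<1,\ |v|<2\}$, and $\omega\le e^{4p}\omega(\gamma(\sigma))$ there. The union of the
$R_\sigma$ over any interval $[0,\sigma_1]$ is again a rectangle, so it meets each further rectangle in a convex set.
By the identity theorem, the inverses patch to a holomorphic map $\iota$ on $\bigcup R_\sigma$ with
$\iota^*Q=-dw^2$ and $\iota(w(\sigma))=\gamma(\sigma)$.

If $t(\sigma)$ stayed bounded along a sequence $\sigma\to\infty$, then $\gamma$ would have an accumulation point.
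So, replacing $w$ by $-w$ if necessary, $t(\sigma)\to+\infty$. It follows that
\begin{equation}\label{eq:L1}
\omega(t,0)\to0\quad(t\to\infty),\qquad\int_0^\infty\omega(t,0)\,dt<\infty .
\end{equation}

{\bf Step I\!I.} \textit{The width.}
For each $t\geq0$, extend the $|Q|$-geodesic $v\mapsto\iota(t+iv)$ in both directions. Let $b(t)\in(0,\infty]$ be the least
value of $|v|$ at which $\omega=1$. The function $b$ is lower semicontinuous, and $\iota$ extends to a local isometry for $|Q|$ on
\[
\Omega=\{t>0,\ |v|<b(t)\}.
\]
Thus $\iota^*Q=-dw^2$ and $\omega<1$ on $\Omega$. By \eqref{eq:L1} and Lemma \ref{lem:local}(2), $b(t)\to\infty$. Put
$c_j=\max_{[j,j+1]}e^{-b}$. By Lemma \ref{lem:regular}, it suffices to prove that $\sum c_j<\infty$.
Translating $t$, we may assume that $\sup c_j$ is as small as we please.

{\bf Step I\!I\!I.} \textit{Summability.}
Fix $m$ with $S_m=c_0+\dots+c_m>0$, and set
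\[
E(t)=3\sum_{j=0}^mc_j\sech\frac{t-j}2 .
\]
Then $E\le e^{-1}$, $|E'|\le E/2$ and $E''\le E/4$. Also $E\ge2c_j$ on $[j,j+1]$ for $j\le m$. Hence
\[
T=\chi(t)\max\{e^{-|v|}-E(t),0\}
\]
has compact support in $\Omega$. The corner along $|v|=-\log E$ contributes a nonnegative measure to $\Delta T$, so
\[
\Delta T-T\ge-2\chi\mu+\tfrac34\chi E\,\mathbf 1_{\{|v|<-\log E\}}-Ce^{-|v|}\mathbf 1_m .
\]
By \eqref{eq:subsuper}, $\int\tanh\omega\,(\Delta T-T)\le0$. With \eqref{eq:L1} this gives
\begin{equation}\label{eq:mass}
\int_1^m\int_{|v|<-\log E}E\tanh\omega\,dv\,dt\le C,
\end{equation}
with $C$ independent of $m$.

Let $E_j=\max_{[j,j+1]}E$, so that $E\ge E_j/2$ on $[j,j+1]$. Suppose $1\le j<m$ and $c_j>0$. There are
$t_j\in[j,j+1]$ and a sign such that $b(t_j)=-\log c_j$ and $\omega=1$ at the point $(t_j,\pm b(t_j))$.
With this sign, consider the unit square
\[
j\le t\le j+1,\qquad -\log E_j-1<\pm v<-\log E_j .
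\]
It lies in the domain of integration of \eqref{eq:mass}. Each of its points is joined to $(t_j,\pm b(t_j))$ by two
segments on which $\omega\le1$, of total length at most $2+\log(E_j/c_j)$. By Lemma \ref{lem:local}(2),
$\omega\ge e^{-2p}(c_j/E_j)^p$ on the square. Thus \eqref{eq:mass} yields
\[
\sum_{j=1}^{m-1}E_j\,(c_j/E_j)^p\le C .
\]
On the other hand $\sum_jE_j\le CS_m$. H\"older's inequality gives
\[
S_m-2\le\sum_{j=1}^{m-1}E_j\,(c_j/E_j)\le C\,S_m^{1-1/p}.
\]
So $S_m$ is bounded, and $Q$ has a funnel.
\end{proof}

\subsection{}
A nonzero constant differential on $\C$ has a funnel. Hence Theorems \ref{thm:Wan} and \ref{thm:onto} give the following.

\begin{Corollary}\label{cor:Hopf}
Let $Q$ be a holomorphic quadratic differential on $\Sigma$, with $Q\not\equiv0$ if $\Sigma=\C$. Then $Q$ is the
Hopf differential of a harmonic diffeomorphism from $\Sigma$ onto $\Hy$ if and only if it has no funnel.
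\end{Corollary}

\begin{Corollary}\label{cor:graphs}
Let $f$ be holomorphic on $\Sigma$, and nonconstant if $\Sigma=\C$. Then $\Re f$ is the height function of a
conformally parametrized entire minimal graph in $\Hy\times\R$ if and only if neither $f$ nor $-f$ has a
holomorphic right inverse on a translate of any domain $\Omega_W$ with $W$ admissible. The graph is determined by $f$ up to
isometries of $\Hy$, and every entire minimal graph arises in this way.
\end{Corollary}
\begin{proof}
A map $(N,\Re f)$ is a conformal minimal immersion onto an entire graph exactly when $N$ is a harmonic diffeomorphism
onto $\Hy$ with $Q=-df^2$. A funnel of $-df^2$ is a map $\iota$ with $f\circ\iota=\pm w+{\rm const}$.
\end{proof}

\begin{Remark}
The normal Gauss map of an entire minimal graph in $\Nil$ is a complete harmonic map \cite{FM}.
So Theorem \ref{thm:onto} also decides when it covers a whole open hemisphere.
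\end{Remark}

\section{Characterization of complete surfaces in $\Min$}\label{sc:complete}
\subsection{}
Let $S$ be a hyperbolic graph with null support function $\varphi$, unit normal $N$ and Hopf differential $Q$.
For $|\alpha|<\pi/2$ and $\varphi(\theta_0)<\infty$, define
\[
\mathcal W_\alpha(\theta_0)=\sum_{j\ge0}\ \sup_{e^{-j-1}\le|\vartheta|\le e^{-j}}
|\vartheta|^{-\sgn(\vartheta)\sin\alpha}
\exp\Big(-\cos\alpha\,\frac{\varphi(\theta_0+\vartheta)-\varphi(\theta_0)}{|\vartheta|}\Big).
\]
Thus $\mathcal W_0$ is the series in \eqref{eq:wiener}.

We first rewrite this series. Rotate so that $\theta_0=0$, and put $\ell_0=(1,0,1)$. Let $\be$ and $\ell_1$
be the images of $(0,1,0)$ and $(-1,0,1)$ under any element of the identity component of the Lorentz group that fixes $\ell_0$. Let $X_0$ be any point
with $\langle X_0,\ell_0\rangle=\varphi(0)$. Set
\[
\bn(x)=\tfrac12(e^x\ell_0+e^{-x}\ell_1),\qquad
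h_\pm(x)=\sup_{X\in S}\langle X-X_0,\bn(x)\pm\be\rangle .
\]
\begin{Lemma}\label{lem:series}
$\mathcal W_\alpha(0)<\infty$ if and only if there is an admissible $V$ such that, for both signs and all large $x$,
\begin{equation}\label{eq:hV}
h_\pm(x)\cos\alpha\mp x\sin\alpha\ge V(x).
\end{equation}
\end{Lemma}
\begin{proof}
The vector $\bn(x)\pm\be$ is null, so it equals $k\,\ell(\theta)$ for some $k>0$. Its product with $\ell_0$ and its second
coordinate give $k(1-\cos\theta)=e^{-x}$ and $k\sin\theta=\pm1+O(e^{-x})$. Hence, for large $x$, we have $\pm\theta>0$,
$x=-\log|\theta|+O(1)$ and $k|\theta|=1+O(|\theta|)$. With $d=(\varphi(\theta)-\varphi(0))/|\theta|$ it follows that
\[
h_\pm(x)=(1+O(|\theta|))\,d+O(1).
\]
Compare $\exp(-h_\pm\cos\alpha\pm x\sin\alpha)$ with the expression under the supremum in $\mathcal W_\alpha(0)$.
They are comparable if $|d|\le1/|\theta|$. Both are $O(|\theta|)$ if $d>1/|\theta|$, and both exceed $1$ if $d<-1/|\theta|$.
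So $\mathcal W_\alpha(0)$ is finite exactly when the suprema of the former over $[j,j+1]$ are summable.
Now apply Lemma \ref{lem:regular}.
\end{proof}

\subsection{}
The second main result describes the associated family in terms of $\varphi$.

\begin{Theorem}\label{thm:family}
Let $S$ be a hyperbolic graph, $|\alpha|<\pi/2$ and $\lambda=ie^{i\alpha}$. Then the following statements are
equivalent{\rm:}
\begin{enumerate}
\item $N^\lambda$ is not a diffeomorphism onto $\Hy$.
\item $\lambda^{-2}Q$ has a funnel.
\item There is $\theta_0$ with $\varphi(\theta_0)<\infty$ and $\mathcal W_\alpha(\theta_0)<\infty$.
\end{enumerate}
\end{Theorem}
\begin{proof}
The equivalence of (1) and (2) is Theorem \ref{thm:onto} together with Lemma \ref{lem:entire}.

$(2)\Rightarrow(3)$: By Lemma \ref{lem:oblique} we may use $\zeta=x+iy\in D_V$ as a natural coordinate for $Q$.
The function $\omega$ is the same for $N$ and $N^\lambda$, so it is integrable along the axis by Theorem \ref{thm:onto}.
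After shrinking, Lemmas \ref{lem:local} and \ref{lem:decay} give
\[
|\nabla\omega|\le p\,\omega,\qquad\omega\le C\delta\quad\text{on }D_V.
\]
For a constant vector $a$, put $a_\pm=\langle a,N\pm E_1\rangle$ and $a_0=\langle a,E_2\rangle$.
Then $\langle a,a\rangle=a_0^2-a_+a_-$, and \eqref{eq:frame} becomes
\begin{equation}\label{eq:ODE}
da_\pm=\pm\cosh\omega\,a_\pm\,dx+\beta_\pm a_0,\qquad
da_0=\tfrac12(\beta_-a_++\beta_+a_-),
\end{equation}
where $\beta_\pm=\sinh\omega\,dy\pm\varpi=O(\omega)$.

Along the axis, parametrized by $x$, this is an integrable perturbation of the system with matrix
$\operatorname{diag}(1,0,-1)$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, there is a basis of $\Min$
for which the triples $(a_+,a_0,a_-)$ are
\[
e^x\big((1,0,0)+o(1)\big),\qquad(0,1,0)+o(1),\qquad e^{-x}\big((0,0,1)+o(1)\big).
\]
Letting $x\to\infty$ in the formula for the scalar product, we see that the third vector is null and orthogonal to the second.
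After a rotation it is a multiple of $\ell_0=(1,0,1)$, and the last two vectors span $\ell_0^\perp$. Take
$\be=(0,1,0)$ and $\ell_1=(-1,0,1)$. We claim that on $D_V$
\begin{equation}\label{eq:asym}
\begin{array}{lll}
a=\ell_0:\quad&a_\pm=O(e^{-x}),\quad&a_0=O(\delta e^{-x}),\\[1mm]
a=\ell_1:&a_\pm=O(e^{x}),&a_0=O(\delta e^{x}),\\[1mm]
a=\be:&a_\pm=O(\delta),&a_0=1+O(\delta^2).
\end{array}
\end{equation}

Consider the axis first. There $|(\log\delta)'|\le\frac12$. In the first two rows, the bound for $a_0$ follows by integrating
the last equation of \eqref{eq:ODE}, from $\infty$ and from $x_0$ respectively. For $a=\be$ all components are bounded.
Variation of constants in the first two equations gives $a_\pm=O(\delta)$, and then $a_0^2=1+O(\delta^2)$.

To find the sign of $a_0$, consider the determinant of the three triples belonging to $\ell_1,\be,\ell_0$.
It equals $4$, as it does for the standard frame, because $(E_1,E_2,N)$ is positively oriented. Scalar products of
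future null vectors are nonpositive, so the asymptotics above force $a_0\to+1$.

Now move from the axis along a line $x={\rm const}$. The coefficients of \eqref{eq:ODE} along this line are $O(\delta)$. For $k=1,2$,
the integral of $\delta^k$ from the axis to a point is at most $C\delta^k$ at that point. Gronwall's inequality shows that each
triple keeps its order of magnitude. Integrating \eqref{eq:ODE} once more then proves \eqref{eq:asym}.

By the Sym formula \eqref{eq:frame},
\[
d\langle X,a\rangle=\tfrac12\sinh\omega\,(a_+-a_-)\,dx+\cosh\omega\,a_0\,dy .
\]
We integrate along the axis, where $\delta^2=e^{-3V/2}$ is integrable, and then along the lines $x={\rm const}$.
For some constant $c$ we obtain, on $D_V$,
\begin{equation}\label{eq:X}
\langle X,\ell_0\rangle=c+O(e^{-x}),\qquad\langle X,\ell_1\rangle=O(e^x),\qquad\langle X,\be\rangle=y+O(1).
\end{equation}
On the axis $N=A\ell_0+O(1)\be+O(e^{-x})\ell_1$, with $A$ comparable to $e^x$. By convexity,
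$\langle X',N\rangle\le\langle X,N\rangle$ for every $X'\in S$. Divide by $A$ and let $x\to\infty$. This gives
$\langle X',\ell_0\rangle\le c$, and so $\varphi(0)=c<\infty$.

Finally, \eqref{eq:X} shows that for every $x+iy\in D_V$,
\[
h_\pm(x)\ge\langle X(x+iy)-X_0,\bn(x)\pm\be\rangle\ge\pm y-C .
\]
Letting $\pm v\to V(x)$ gives \eqref{eq:hV} with $V-C$ in place of $V$. By Lemma \ref{lem:series}, (3) holds.

$(3)\Rightarrow(2)$: Let $\theta_0=0$. Since $\varphi$ is finite at a second point, we can choose $\ell_1$ and $X_0$ with
\begin{equation}\label{eq:planes}
\sup_S\langle X-X_0,\ell_0\rangle=\sup_S\langle X-X_0,\ell_1\rangle=0 .
\end{equation}
Take $X_0$ as origin. By Lemma \ref{lem:series} and shrinking, \eqref{eq:hV} holds for $x\ge x_0$, with $V>0$ and
$|V'|,|V''|\le\varepsilon$. We shall construct coordinates $(x,y)$ on $S$ and show that $x+iy$ is close to a natural coordinate on $D_V$.

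{\bf Step I.} \textit{A partial Legendre transform.}
Each slice $S\cap\{\langle X,\be\rangle=y\}$ is an entire, spacelike, strictly convex curve in a Minkowski plane. By
\eqref{eq:planes} it lies in the future light cone of that plane. Hence for every $x\in\R$ it has exactly one point $X(x,y)$ with
normal $\bn(x)$. This point minimizes $-\langle X,\bn(x)\rangle$ on the slice. Let $r(x,y)\ge0$ be the minimum. Then
\[
X=y\,\be+r\,\bn-r_x\bn',\qquad N=\frac{\bn+r_y\be}{\sqrt{1-r_y^2}},
\]
and $(x,y)$ are positively oriented global coordinates on $S$, with $|r_y|<1$. Put $\varrho=r-r_{xx}>0$. Differentiating,
\begin{equation}\label{eq:three}
\begin{gathered}
\langle dX,dX\rangle=(1-r_y^2)\,dy^2+(\varrho\,dx-r_{xy}dy)^2,\qquad
\langle dX,dN\rangle=\frac{\varrho\,dx^2+r_{yy}dy^2}{\sqrt{1-r_y^2}},\\
\langle dN,dN\rangle=\frac{dx^2}{1-r_y^2}+\frac{(dr_y)^2}{(1-r_y^2)^2}.
\end{gathered}
\end{equation}
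Curvature $-1$ means that the first two forms have equal determinants, that is,
\begin{equation}\label{eq:r}
r_{xx}+\frac{r_{yy}}{(1-r_y^2)^2}=r .
\end{equation}
Also $r_{yy}>0$. Since $h_\pm(x)=\sup_y(\pm y-r)$, the function $r\mp y$ decreases to $-h_\pm(x)$ as $y\to\pm\infty$.

{\bf Step I\!I.} \textit{The function $r$ is bounded on $D_V$.}
The domain $D_V$ is given by $Y_-(x)<y<Y_+(x)$, where $Y_\pm=x\tan\alpha\pm V/\cos\alpha$. Condition \eqref{eq:hV}
says that $h_\pm\ge\pm Y_\pm$. Choose a smooth convex function $G$ with $G(\tau)=0$ for $\tau\le0$ and $G'(\tau)=1-2\tau^{-2}$
for $\tau\ge2$. Then $G(\tau)\ge\tau-C$ and $G''/(1-G'^2)^2\le G+C$. For a constant $A$, put
\[
\bar r=A+G(y-Y_+(x))+G(Y_-(x)-y).
\]
At each point at most one of the last two terms is nonzero. Moreover $\bar r_{xx}$ is bounded. So for large $A$,
\[
\bar r_{xx}+\frac{\bar r_{yy}}{(1-\bar r_y^2)^2}\le\bar r .
\]
The same inequality holds for $\bar r+\sigma e^x$, for any $\sigma>0$. We compare this function with $r$ on $[x_0,x_1]\times\R$.

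Since $r(x_0,y)\le r(x_0,0)+|y|$, we have $r<\bar r$ on $x=x_0$ if $A$ is large. By the monotone convergence in Step I and
compactness, $r\le\pm(y-Y_\pm)+1$ on $[x_0,x_1]$ once $\pm y$ is large enough. So $r<\bar r$ there too, provided $A$ exceeds a constant that depends only on $G$.

Next, by \eqref{eq:planes} there is $X_*\in S$ with $-\langle X_*,\ell_0\rangle\le\sigma$. Together with $|r_y|<1$, this gives
$r\le\frac12\sigma e^x+|y|+C_\sigma$ for $x\ge x_0$. Since $\bar r\ge|y|-C(1+x)$, we have $r<\bar r+\sigma e^x$ on $x=x_1$
for all large $x_1$.

At a positive interior maximum of $r-\bar r-\sigma e^x$ we would have $r_y=\bar r_y$, and \eqref{eq:r} would give
$r\le\bar r+\sigma e^x$. This is a contradiction. Letting $x_1\to\infty$ and $\sigma\to0$, we conclude that $r\le\bar r$.
In particular $0\le r\le A$ on $D_V$.

{\bf Step I\!I\!I.} \textit{The natural coordinate.}
By convexity in $y$, $|r_y|\le A/(V-|v|)$. After shrinking, we therefore have $(1-r_y^2)^{-2}\le\frac{11}{10}$, and Lemma \ref{lem:decay} gives
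$r\le C\delta$. Equation \eqref{eq:r} is now uniformly elliptic. Apply the two-dimensional interior $C^{1,\gamma}$ estimate
\cite[Theorem 12.4]{GT} and then Schauder estimates. After shrinking again,
\[
r+|Dr|+|D^2r|\le C\delta\quad\text{on }D_V.
\]
By \eqref{eq:three} and \eqref{eq:r}, the form $\Theta=dx+i(1-r_y^2)\,dy$ has type $(1,0)$. By \eqref{eq:forms} and \eqref{eq:three},
$\Re Q=dx^2-dy^2+O(\delta^2)$. Hence $Q=(1+O(\delta^2))\Theta^2$. After a further shrinking, $Q$ has no zeros on $D_V$, and
it has a natural coordinate $\zeta$ there with
\[
d\zeta=dx+i\,dy+O(\delta^2).
\]
Integrate along the axis and along the lines $x={\rm const}$. Shrinking once more and adding a constant to $\zeta$, we get
$\zeta=x+iy+\kappa$ with $|\kappa|<1$ and $|D\kappa|\le\frac12$.

By the contraction principle, every point whose closed unit disc lies in $D_V$ has a unique preimage under $\zeta$ in that disc.
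This defines a holomorphic right inverse of $\zeta$, with values in $S$, on a shrunken domain $D_V$. By Lemma \ref{lem:oblique},
$\lambda^{-2}Q$ has a funnel.
\end{proof}

\subsection{}
Taking $\alpha=0$ solves the isometric embedding problem.

\begin{Corollary}\label{cor:isometric}
A hyperbolic graph is complete if and only if \eqref{eq:wiener} holds at every $\theta_0$ with $\varphi(\theta_0)<\infty$.
Consequently, up to the reflection $x_3\mapsto-x_3$ and precomposition with isometries of $\Hy$, the smooth isometric immersions
$\Hy\to\Min$ are exactly the hyperbolic graphs given by the lower semicontinuous functions $\varphi\not\equiv+\infty$ with this property.
\end{Corollary}
\begin{proof}
By \eqref{eq:forms}, the metric of $S$ is $\langle dN^i,dN^i\rangle$. So the first assertion follows from Theorems \ref{thm:onto} and
\ref{thm:family}. On a complete spacelike surface, the projection to the $(x_1,x_2)$-plane does not decrease lengths, and so it is a
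diffeomorphism. If the curvature is $-1$, the resulting graph is strictly convex or strictly concave. Finally, \eqref{eq:wiener}
forces $\varphi$ to be finite at infinitely many points, so Theorem \ref{thm:BSS} applies.
\end{proof}

\begin{Remark}
By scaling, the criterion for curvature $-k^2$ is \eqref{eq:wiener} with $k\varphi$ in place of $\varphi$.
\end{Remark}

\section{Examples}\label{sc:examples}
In the first two examples, $\varphi$ is smooth away from $0$ and $\varphi(0)=0$. Every $\mathcal W_\alpha(\theta_0)$ with
$\theta_0\ne0$ is then infinite, so only $\theta_0=0$ matters.

\subsection{The threshold for completeness}
Let $\varphi(\theta)=\beta|\theta|\log\log(1/|\theta|)$ near $0$, with $\beta>0$. For curvature $-k^2$, the series is comparable to
$\sum j^{-k\beta}$. Thus the surface is complete if and only if $k\beta\le1$. In particular, completeness can depend on the
curvature as well as on $\varphi$.

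\subsection{An arc of non-surjective maps}
Let $\varphi(\theta)=\beta|\theta|\log(1/|\theta|)$ near $0$, with $\beta>0$. The $j$-th term of $\mathcal W_\alpha(0)$ is comparable to
$\exp(j|\sin\alpha|-j\beta\cos\alpha)$. So $N^{ie^{i\alpha}}$ fails to be onto exactly when $|\tan\alpha|<\beta$.
Taking $\alpha=0$, we see that the surface is incomplete, although $\varphi$ is H\"older continuous for every exponent less than $1$.

\subsection{Unbounded differentials on the disc}
Put $M(z)=(1-|z|^2)|q(z)|^{1/2}$. Wan's theorem on bounded $M$ extends as follows: \textit{if
\[
\limsup_{|z|\to1}\frac{M(z)}{\log\log\frac1{1-|z|}}<\frac4\pi,
\]
then $q\,dz^2$ is the Hopf differential of a harmonic diffeomorphism from $\D$ onto $\Hy$. The constant $4/\pi$ cannot be increased.}

Indeed, let $d$ be the hyperbolic distance from $0$. The hypothesis gives $M\le\beta\log(1+d)+C$ with $\beta<4/\pi$.
Suppose that $\iota$ is a funnel, with $|W'|\le\varepsilon$. For large $t$, the domain $\Omega_W$ contains the rectangle centered at $t$ with
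half-sides $W(t)/\sqrt\varepsilon$ and $(1-\sqrt\varepsilon)W(t)$. The strip $|v|<1$ has conformal radius $4/\pi$ at $0$. So for small
$\varepsilon$ the Schwarz lemma gives
\[
M(\iota(t))=\frac{1-|\iota(t)|^2}{|\iota'(t)|}\ge\beta'W(t)\quad\text{with }\beta'>\beta .
\]
In particular, the axis has bounded hyperbolic speed, so $d(\iota(t))\le Ct$. Hence $W(t)\le(\beta/\beta')\log t+C$, and $W$ is not admissible.

For sharpness, take $W(t)=b\log(t+2)$ with $b>1$, and transfer $-dw^2$ from $\Omega_W$ to $\D$ by a Riemann map. This differential has a funnel.
Here $M$ is the conformal radius of $\Omega_W$. It is at most $(4/\pi+o(1))W(t)$, because the rescaled domains converge to a strip.
By Koebe's theorem, $d\ge t/(C\log t)$ for large $t$. So the upper limit is at most $4b/\pi$.

\appendix
\section{Local estimates}\label{sc:local}
\subsection{}
We prove Lemma \ref{lem:local}(1). By passing to smaller discs and taking a limit, we may assume that $\omega$ is bounded.
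The function $b=\log(6/(1-|z|^2))$ satisfies $\Delta b=e^{2b}/9$ and tends to $\infty$ at the boundary.
At a positive maximum of $\omega-b$ we would have $\omega>1$, and hence $\Delta\omega\ge e^{2\omega}/8>\Delta b$. This is impossible, so $\omega\le b$.

\subsection{}
We prove Lemma \ref{lem:local}(2). By \eqref{eq:Gauss}, the curvature $K$ of the complete metric $ds^2$ lies in $[-\frac14,0]$.
On the geodesic unit ball about any point, solve $\Delta_{ds^2}f=K$ with zero boundary values. The distance $d$ from the center satisfies
$\Delta_{ds^2}d^2\ge4$, so $0\le f\le\frac1{16}$. The metric $e^{2f}ds^2$ is flat. Its exponential map at the center gives a conformal
parameter $z\in\D$ in which $-\frac1{16}\le u\le0$.

In this parameter $|q|\le1$ and $|\Delta u|\le\frac14$. So $q$ and $u$ have universally bounded gradients on $|z|\le\frac12$, and
$e^{-2\omega}=|q|e^{-2u}$ is uniformly Lipschitz. If $\omega(0)\le1$, it follows that $\omega\le2$ on a disc of universal radius. On that disc,
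$\omega$ is a positive solution of $\Delta\omega=|q|\sinh\omega\cosh\omega$, which we regard as a linear equation with bounded potential.
Harnack's inequality and the interior gradient estimate give $|\nabla\omega(0)|\le C\omega(0)$. Since $|q(0)|$ is bounded below,
the same estimate holds in a natural coordinate.

\end{document}
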